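\documentclass[12pt,a4paper]{amsart}
\usepackage{amsfonts,amssymb,amsmath}

\newcommand{\op}{\operatorname}
\newcommand{\m}{\mathbb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\begin{document}

\title{Algebraic embedding theorems for manifolds with compact group actions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 57S15, 14P25; Secondary 57R85}
\keywords{Equivariant embeddings, real algebraic sets, torus actions, equivariant bordism}

\begin{abstract}
We prove that every closed smooth $G$-manifold embeds equivariantly in a representation as a nonsingular real algebraic set if the compact Lie group $G$ has a normal abelian subgroup of odd index, or has no elements of order four. We then show that these are exactly the two maximal classes of compact Lie groups, closed under products and closed subgroups, for which this equivariant Nash--Tognoli theorem is true. The theorem fails for some finite groups all of whose Sylow subgroups are abelian, and for all classical groups of large rank.
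\end{abstract}

\maketitle

\section{Preface}

Two classical embedding theorems lie behind this paper.\\

{\bf Theorem (Mostow--Palais).} A closed manifold with a smooth action of a compact Lie group $G$ embeds equivariantly in an orthogonal representation of $G$.\\

{\bf Theorem (Nash--Tognoli).} A closed smooth manifold embeds in a Euclidean space as a nonsingular real algebraic set.\\

Buchstaber and Kustarev \cite{BK} showed that for a quasitoric manifold the first embedding can be given by real-algebraic functions. We ask when one embedding can satisfy the conclusions of both theorems. The image of such an embedding is called an {\it algebraic model} of the $G$-manifold.

The algebraic realization conjecture of Dovermann and Masuda \cite{DM} predicts that an algebraic model always exists. They reduced the question to equivariant bordism and answered it for semifree actions and for products of a group of odd order with an elementary abelian $2$-group. Equivariant vector bundles were considered in \cite{DMS}. Dovermann and Wasserman treated finite cyclic groups and groups with a cyclic Sylow $2$-subgroup (see \cite{DW}).

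Consider two conditions on a compact Lie group $G$:
\begin{itemize}
\item[(A)] $G$ has a closed normal abelian subgroup of finite odd index;
\item[(B)] $G$ has no elements of order four, that is, $G$ is finite and its Sylow $2$-subgroups are elementary abelian.
\end{itemize}
Each condition is inherited by closed subgroups and finite products. Our first result is that under either condition every closed $G$-manifold has an algebraic model, on which any finite family of $G$-vector bundles given in advance is algebraic (theorem \ref{main}).

The second result is the converse. If $G$ satisfies neither (A) nor (B), then the conjecture fails for a closed subgroup of $G^{18}$ (theorem \ref{class}). So the conjecture holds throughout a class of groups closed under products and closed subgroups if and only if all its members satisfy (A) or all satisfy (B). The two classes cannot be merged: the conjecture holds for all subgroups of powers of $S_3$ and of powers of $\m Z_4$, but fails for a subgroup of $S_3^7\times\m Z_4^3$. It also fails for $SU(n)$, $n\geqslant 24$ (corollary \ref{connected}). We do not decide the conjecture for each individual group outside the two classes.

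The positive result rests on the fact that, modulo manifolds of smaller dimension, a $G$-vector bundle matters only through its fibre at a generic point (proposition \ref{generic}). The idea of simplifying an action by blow-ups is due to Wasserman \cite{W}, and our bordisms are versions of those of Conner and Floyd \cite{CF}. The negative result comes from a restriction on cup products in quotients of real algebraic threefolds (proposition \ref{obstruction}). It was suggested by the use of unramified classes in Noether's problem by Saltman and Bogomolov. For their role in equivariant bordism see \cite{Sa,COS}.

\section{Notation}

$G$ is a compact Lie group; actions are smooth and need not be effective; representations and vector bundles are real and carry invariant metrics;

$\m Z_k$ is the cyclic group of order $k$, and $D_{2k}$ is the dihedral group of order $2k$; a {\it section} of $G$ is a quotient of a closed subgroup;

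$\m C_\lambda$ is the real plane on which a group acts by a character $\lambda$ with values in $U(1)$;

$\op{Gr}_k(V)\subset\op{End}V$ is the Grassmannian, realized as the set of orthogonal projections of rank $k$;

$D(\nu)$ and $\m P(\nu)$ are the disc bundle and the real projectivization of a bundle $\nu$, and $\mathcal O(1)$ is the dual of the tautological bundle on $\m P(\nu)$; a pullback is often denoted by the same letter as the original bundle;

cohomology has coefficients in $\m Z_2$ unless stated otherwise, and bordism is unoriented.

\section{Algebraic models and equivariant bordism}

An {\it algebraic $G$-set} is an invariant zero set $X$ of polynomials on a representation $V$. It is {\it nonsingular} of dimension $n$ if near each of its points it is cut out by $\dim V-n$ polynomials that vanish on $X$ and have independent differentials. Equivalently, $\op{Spec}\m R[X]$ is smooth of dimension $n$ at the points of $X$. A map is {\it regular} if its components are quotients of polynomials whose denominators have no zeros on $X$. A $G$-bundle on $X$ is {\it algebraic} if it is induced by an equivariant regular map to a Grassmannian. By the Weierstrass theorem and averaging, an equivariant continuous map from a compact $X$ to a representation is a uniform limit of equivariant polynomial maps.

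\begin{definition}
An {\it equipped manifold} $(M;E_1,\ldots,E_r)$, $r\geqslant0$, is a closed $G$-manifold with a finite list of $G$-bundles. It is {\it algebraic} if it is equivariantly isomorphic to a nonsingular algebraic $G$-set with a list of algebraic bundles. Its bordism class is denoted by $[M;E_i]$.
\end{definition}

\begin{theorem}[{\cite[Theorem C]{DM}}]
\label{dm}
Let $f\colon M\to Y$ be an equivariant map from a closed $G$-manifold to a nonsingular algebraic $G$-set. Suppose that $f$ is equivariantly bordant to a regular map from a compact nonsingular algebraic $G$-set, possibly empty. Then $M$ has an algebraic model on which $f$ is equivariantly homotopic to a regular map.
\end{theorem}

Take for $Y$ a product of Grassmannians of sufficiently large representations, treating each list of ranks separately. We obtain the following form of the theorem.

\begin{corollary}
\label{bord}
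An equipped manifold bordant to a disjoint union of algebraic ones is algebraic.
\end{corollary}

\begin{lemma}
\label{operations}
\begin{enumerate}
\item Sums, tensor products and regular pullbacks of algebraic bundles are algebraic. If $\nu$ is an algebraic bundle on a nonsingular algebraic $G$-set, then $\m P(\nu)$ is a nonsingular algebraic $G$-set, its projection is regular, and $\mathcal O(1)$ is algebraic.
\item If $(M;E_i\oplus V_i)$ is algebraic for some representations $V_i$, then $(M;E_i)$ is algebraic.
\item If $L\subset G$ is a closed subgroup and the equipped $L$-manifold $(M;E_i)$ is algebraic, then so is $(G\times_LM;G\times_LE_i)$.
\item Let $X$ be a nonsingular algebraic $G$-set, $H\subset G$ a closed subgroup and $U$ a representation of $H$. Then $S=\{x\in X^H\colon T_xX\cong U\}$ is a nonsingular algebraic set. The $H$-isotypic components of $TX|_S$ are algebraic bundles.
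\end{enumerate}
\end{lemma}

{\it Proof.}
(1) This is standard. If $\nu$ is given by $p\colon X\to\op{Gr}_k(V)$, then $\m P(\nu)=\{(x,\ell)\in X\times\op{Gr}_1(V)\colon p(x)\ell=\ell\}$.

(2) Approximate the inclusion of $V_i$ into the algebraic bundle $E_i\oplus V_i$ by a regular equivariant monomorphism $A$. The projection $A(A^*A)^{-1}A^*$ onto its image is regular, and the orthogonal complement of the image is isomorphic to $E_i$.

(3) Every representation of $L$ is contained in a representation of $G$. After replacing the model of $M$ by the graph of the classifying maps, we may assume that $M$ lies in a representation $V$ of $G$ and that these maps are restrictions of linear $G$-maps. Let $v$ be a vector with stabilizer $L$ in another representation of $G$. The orbit $Gv$ is a level set of the invariant polynomials, and it is nonsingular by homogeneity.

Choose an $L$-equivariant polynomial map $f$ from $V$ to a representation of $G$ whose components generate the ideal of $M$. Put $\tilde f(gv,x)=gf(g^{-1}x)$. The coefficients of $\tilde f$, as a polynomial in $x$, are $G$-finite functions on $Gv$. Such functions are polynomial, because polynomials are dense in $C(Gv)$ and the isotypic components of $C(Gv)$ are finite-dimensional. The zero set of $\tilde f$ in $Gv\times V$ is $G\times_LM$. It is nonsingular, since the differential of $\tilde f$ along $V$ has rank $\dim V-\dim M$. The same linear maps classify the induced bundles.

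(4) Let $X\subset V$. The orthogonal projection $p(x)$ onto $T_xX$ is regular in $x$, and $S$ is given in $X\cap V^H$ by the equations $\op{tr}(hp(x))=\op{tr}(h|_U)$, $h\in H$. The set $S$ is open in the manifold $X^H$, and $T_xX^H=T_xX\cap V^H$. So the equations of $X$ and $V^H$ have the required rank. The isotypic components are given by the products of $p(x)$ with the isotypic projections of $V$.
$\Box$

\section{Blow-ups and equivariant vector bundles}

By a {\it blow-up} we mean the real blow-up along a closed invariant submanifold of positive codimension. Bundles are pulled back to it.

Let $D\subset M$ be a closed invariant smooth hypersurface and $K\subset E|_D$ an invariant subbundle. The {\it modification} $E^+$ of $E$ along $K$ is defined as follows. If $y$ is a local equation of $D$, then the sections of $E^+$ are those sections $s$ of $E$ outside $D$ for which $ys$ extends smoothly and $ys|_D$ lies in $K$. On a tubular neighbourhood of $D$ we have
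\begin{equation}
\label{modif}
E^+\cong (K\otimes\mathcal O(D))\oplus K^\perp .
\end{equation}
For $K=0$ the bundle does not change.

\begin{lemma}
\label{blow}
Let $\hat M\to M$ be the blow-up along a submanifold $F$ with normal bundle $\nu$. Let $K_i\subset E_i|_F$ be invariant subbundles, and let $E_i^+$ be the corresponding modifications along the exceptional hypersurface. Then
$$
[M;E_i]+[\hat M;E_i^+]=[\m P(\nu\oplus\m R);\,(K_i\otimes\mathcal O(1))\oplus K_i^\perp].
$$
If all equipped $G$-manifolds of dimension less than $\dim M$ are algebraic, then $(M;E_i)$ is algebraic if and only if $(\hat M;E_i^+)$ is.
\end{lemma}

{\it Proof.}
Both $M$ and $\m P(\nu\oplus\m R)$ contain $D(\nu)$. The bundles agree there, because $\mathcal O(1)=\mathcal O(\m P(\nu))$ is trivialized outside $\m P(\nu)$. Attach $D(\nu)\times[0,1]$ to the cylinder on $M\sqcup\m P(\nu\oplus\m R)$ along these two copies of $D(\nu)$. The new boundary is obtained from $M$ by replacing $D(\nu)$ with the closure of $\m P(\nu\oplus\m R)\setminus D(\nu)$. The inversion $w\mapsto w/|w|^2$ identifies this closure with the blow-up of $D(\nu)$, and by (\ref{modif}) the resulting bundles are $E_i^+$. The last assertion follows from lemma \ref{operations}(1) and corollary \ref{bord}.
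$\Box$

Suppose that $M/G$ is connected. Then the space of principal orbits is connected, so the data $(G_x,(E_i)_x)$ at different principal points $x$ are conjugate. These data, and the connectedness of $M/G$, are preserved by blow-ups.

We use functorial principalization \cite[Theorem 3.35]{K} in the following form. Let $I$ be an ideal sheaf on a smooth $\m R$-scheme of finite type, nonzero on every component. Then a sequence of blow-ups with smooth centres over the zero set of $I$ turns $I$ into the ideal of a divisor with simple normal crossings. The sequence is preserved by all automorphisms that preserve $I$. The next lemma is an equivariant form of the well-known diagonalization of a morphism by blow-ups.

\begin{lemma}
\label{diag}
Let $M/G$ be connected. Let $E,E'$ be $G$-bundles such that $E_x$ embeds $G_x$-equivariantly in $E'_x$ at principal points, and let $k=\op{rk}E$. After finitely many blow-ups there are invariant real-analytic structures on $M$, $E$, $E'$ and an equivariant analytic morphism $\varphi\colon E\to E'$ with the following property. Near each point, in suitable frames, $\varphi(e_j)=m_je'_j$ for $j=1,\ldots,k$, where the $m_j$ are monomials in one system of local coordinates.
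\end{lemma}

{\it Proof.}
Two copies of $(M;E,E')$ form a boundary. By corollary \ref{bord} we may regard $M$ as a union of components of a compact nonsingular algebraic $G$-set $X$, with $E,E'$ given by regular projections $p,p'$. Extend an embedding $E_x\to E'_x$ to a smooth equivariant morphism, and approximate it by $\varphi=p'Qp$ with $Q$ equivariant and polynomial. Then $\varphi$ has rank $k$ somewhere on each component of $M$.

Let $I_j$ be the ideal of regular functions generated by the $(j\times j)$-minors of $\varphi$. It is $G$-invariant. Apply principalization to $(I_1\cdots I_k)\cap\m R[X]$ on those components of the smooth locus of $\op{Spec}\m R[X]$ that meet $M$. On real points we obtain a sequence of blow-ups of $M$. After it, $I_1\cdots I_k$ is generated by a monomial in each local ring of analytic germs. Each $I_j$ is then invertible, hence principal, and by unique factorization it is generated by a monomial.

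Some entry of $\varphi$ generates $I_1=(m_1)$. Row and column operations therefore bring $\varphi$ to the form $m_1\op{diag}(1,\varphi')$. Since $I_j(\varphi)=m_1^jI_{j-1}(\varphi')$, the argument can be repeated for $\varphi'$.
$\Box$

\begin{corollary}
\label{sub}
Under the assumptions of lemma \ref{diag}, after finitely many blow-ups $E'$ contains an invariant subbundle that is isomorphic to $E$ over a dense invariant open set.
\end{corollary}

{\it Proof.}
The local spans of $e'_1,\ldots,e'_k$ coincide with the image of $\varphi$ on a dense set, so they fit together.
$\Box$

\begin{proposition}
\label{generic}
Let $M/G$ be connected, and suppose that all equipped $G$-manifolds of dimension less than $\dim M$ are algebraic. If $(E_i)_x\cong(E'_i)_x$ as representations of $G_x$ at principal points, then $(M;E_i)$ is algebraic if and only if $(M;E'_i)$ is.
\end{proposition}

{\it Proof.}
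It suffices to change one bundle $E$ to $E'$. By lemma \ref{blow} we may use blow-ups and modifications freely. Take $\varphi$ from lemma \ref{diag}. The hypersurface $\det\varphi=0$ has normal crossings. For $j=\dim M,\ldots,2$ in turn, blow up the locus where $j$ branches of its strict transform meet. The local form of $\varphi$ persists, and the zero set of $\det\varphi$ becomes a finite union of smooth closed invariant hypersurfaces.

Let $D$ be one of them, with local equation $y=0$. The vectors $e_j$ such that $y$ divides $m_j$ span a subbundle $K\subset E|_D$. It is well defined and invariant, because it equals $\ker\varphi$ on a dense subset of $D$. The modification $E^+$ along $K$ has a frame in which these $e_j$ are replaced by $e_j/y$. So $\varphi$ extends to a morphism $E^+\to E'$ of the same local form. The order of its determinant drops on each component of $D$ where it was positive, and the other orders do not change. By compactness, finitely many such steps make $\varphi$ an isomorphism.
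$\Box$

We also need to pass to subgroups of odd index. Recall from \cite[\S17]{CF} that the bordism class of a map $f\colon Y\to B$ to a finite complex is determined by the numbers $\langle w\cdot f^*c,[Y]\rangle$, where $w$ is a polynomial in the Stiefel--Whitney classes of $Y$ and $c\in H^*(B)$. Moreover, singular manifolds representing a basis of $H_*(B)$ generate the bordism of $B$ as a module over the bordism ring.

\begin{lemma}
\label{odd}
Let a closed normal subgroup $H\subset G$ act trivially on $M$ and on a finite $G$-set $\Omega$ of odd cardinality. If all the groups $G_x/H$ are finite $2$-groups, then $[M\times\Omega;E_i]=[M;E_i]$.
\end{lemma}

{\it Proof.}
We omit the bundles from the notation and put $e[M]=[M]+[M\times\Omega]$. The complement of the diagonal in $\Omega\times\Omega$ bounds equivariantly: join $(a,b)$ to $(b,a)$ by a segment. Hence $e^2=e$.

We prove $e[M]=0$ by induction on the maximal order $2^j$ of the groups $G_x/H$. The points where this order is attained form a closed invariant submanifold $F$ with locally constant orbit type. Let $\nu$ be its normal bundle. The corresponding submanifold of $M\times\Omega$ is $F'=\{(x,a)\colon x\in F,\ a\in\Omega^{G_x}\}$. Since $|\Omega^{G_x}|$ is odd, the map $F'\to F$ is the pullback of a covering $F'/G\to F/G$ of odd degree between closed manifolds. This covering has the same characteristic numbers as the identity of $F/G$, so the two maps are bordant.

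Pull this bordism back to a $G$-bordism $B\to F$ between $F$ and $F'$. Attach $D(\nu|_B)$ to the cylinder on $M\sqcup(M\times\Omega)$ along the tubular neighbourhoods of $F$ and $F'$. The bundles extend as pullbacks from $F$. We get $e[M]=[M_1]$, where all the groups $G_x/H$ for $M_1$ are $2$-groups of order less than $2^j$; if $j=0$, then $M_1$ is empty. Therefore $e[M]=e^2[M]=e[M_1]=0$.
$\Box$

\section{Algebraic embeddings of $G$-manifolds}

\begin{theorem}
\label{main}
Let $G$ satisfy {\rm(A)} or {\rm(B)}. Then every equipped $G$-manifold is algebraic. In particular, every closed $G$-manifold has an equivariant embedding in a representation whose image is a nonsingular real algebraic set.
\end{theorem}

\begin{example}
Suppose that a group of odd order acts on the combinatorial data of a quasitoric manifold. Then the manifold carries an action of an extension of this group by the torus, and the extension satisfies (A). The theorem applies equally to all other actions of such extensions, whatever their orbit spaces and stabilizers. Condition (B) holds for $A_5$, for the simple groups $SL_2(\m F_{2^k})$, $k\geqslant2$, and for all subgroups of their products.
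\end{example}

The rest of the section contains the proof. For groups of type (B) it uses a fact about real representation rings.

\begin{lemma}
\label{ro}
Let $G$ satisfy {\rm(B)}, and let $H$ be a normal subgroup such that $G/H$ is a $2$-group. Then every $G$-invariant element $x\in RO(H)$ is the restriction of an element of $RO(G)$.
\end{lemma}

{\it Proof.}
The element $|G/H|\,x$ is the restriction of $\op{Ind}_H^Gx$. So it is enough to extend an odd multiple of $x$.

By the Witt--Berman theorem \cite[\S12.6]{Se}, some odd integer $l$ has the form $\sum_j\op{Ind}_{L_j}^Ga_j$ with $a_j\in RO(L_j)$. Here each $L_j$ is a semidirect product $C\rtimes Q$ of a cyclic group $C$ of odd order and a $2$-group $Q$, whose elements act on $C$ trivially or by inversion. In our case $Q$ is elementary abelian, and $H\cap L_j=C\rtimes Q_0$ with $Q_0\subset Q$.

The restriction $RO(L_j)\to RO(H\cap L_j)$ is surjective. Indeed, if $Q_0$ acts nontrivially on $C$, then it has a complement in $Q$ that centralizes $C$, and $H\cap L_j$ is a direct factor of $L_j$. Otherwise an irreducible representation of $C\times Q_0$ is the product of a representation of $C$ and a sign character of $Q_0$. The first factor extends through the dihedral group, and the second extends to $Q$.

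Choose $b_j\in RO(L_j)$ extending $x|_{H\cap L_j}$. Since $x$ is $G$-invariant, the formula for induced characters shows that $\sum_j\op{Ind}_{L_j}^G(a_jb_j)$ restricts to $lx$.
$\Box$

{\it Proof of theorem \ref{main}.}
We use induction on $n=\dim M$, for all groups of the two classes at once. We may assume that $M/G$ is connected. By lemma \ref{blow} we may blow up $M$ whenever we wish.

{\it Step 1: simplification of the stabilizers} (compare \cite{W}).
Let $H$ be a principal stabilizer. Choose a representation $V$ containing a vector with stabilizer $H$, and put $d=\dim V^H$. Apply corollary \ref{sub} $d$ times, with $E$ the trivial line bundle and $E'$ the orthogonal complement in $M\times V$ of the line bundles already found. We obtain orthogonal invariant line bundles $\Lambda_1,\ldots,\Lambda_d\subset M\times V$ whose sum at a principal point $x$ is $V^{G_x}$.

This sum defines an equivariant map $M\to\op{Gr}_d(V)$. By density its image is the orbit of the subspace $V^H$. Hence $M=G\times_LM_0$, where $L$ is the stabilizer of this subspace and $M_0$ is the fibre over it. The kernel of the action of $L$ on $V^H$ is $H$. The principal points of $M_0$ have stabilizer $H$, so $H$ acts trivially on $M_0$. For every $x\in M_0$ the group $L_x$ preserves the lines $(\Lambda_j)_x$, so $L_x/H\subset\{\pm1\}^d$.

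By lemma \ref{operations}(3) we may replace $(G,M)$ with $(L,M_0)$. If the dimension drops, we are done.

{\it Step 2: reduction to an abelian quotient.}
The group $G$ has a closed abelian subgroup $P$ of odd index such that $\pi_0(P)$ is a $2$-group. In case (A) we take $P$ normal. By lemma \ref{odd} for $\Omega=G/HP$, the equipped manifold $M$ is bordant to $G\times_{HP}M$. By corollary \ref{bord} and lemma \ref{operations}(3), we may replace $G$ with $HP$. We may then replace $M$ with a connected component, $G$ with the stabilizer of this component, and $P$ with its intersection with the stabilizer.

Now $M$ is connected and $G=HP$. The group $W=G/H$ is abelian and acts effectively, and $\pi_0(W)$ is a $2$-group.

{\it Step 3: standard bundles.}
We reduce to the following situation.
\begin{itemize}
\item[$(*)$] There are a torus $Z=(S^1)^q\subset\m C^q$, a homomorphism $W\to Z$ whose kernel is annihilated by $2$, and an equivariant map $f\colon M\to Z$, where $G$ acts on $Z$ by translations. All the $E_i$ are pullbacks of algebraic $G$-bundles on $Z$.
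\end{itemize}

In case (B) the group $W$ is elementary abelian, and we let $Z$ be a point. Since $M$ is connected, the class of $(E_i)_x$ in $RO(H)$ is $G$-invariant. Lemma \ref{ro} gives representations $V_i,V'_i$ of $G$ with $(E_i)_x\oplus V_i\cong V'_i$ over $H$. By lemma \ref{operations}(2) and proposition \ref{generic}, we may replace $E_i$ with $M\times V'_i$.

In case (A) let $C$ be the centre of $G$. For $a\in P$ the product $\prod_{g\in G/P}gag^{-1}$ lies in $C$, and its image in $W$ is that of $a^{|G/P|}$. Raising to an odd power is surjective on $W$. Hence $G=HC$. In particular, the $H$-isotypic components of the $E_i$ are $G$-bundles. Let $E$ be one of them, with fibre $u^{\oplus m}$ and $u$ irreducible.

If $\op{End}_Hu\ne\m R$, then $u$ underlies an irreducible complex representation. The group $C\cap H$ acts on it by a character. Extending this character to $C$, we extend $u$ to $G$.

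If $\op{End}_Hu=\m R$, then $C\cap H$ acts on $u$ by signs. Extend this character to $\lambda\colon C\to U(1)$. Then $u\otimes\m C_\lambda$ is a representation of $G$ extending $u\oplus u$, so for even $m$ the fibre of $E$ again extends to $G$.

Suppose that $m$ is odd. The set $\op{Gr}_1(\m C_\lambda)$ is affinely isomorphic to $S^1$, with $W$ acting by the character $\lambda^2$. The subspaces $u\otimes\ell$, $\ell\in\op{Gr}_1(\m C_\lambda)$, form an algebraic $G$-bundle on it with fibre $u$. On the $C$-equivariant line bundle $\det\op{Hom}_H(u,E)$ the group $C\cap H$ acts by $\lambda$. Corollary \ref{sub} for the group $C$ therefore gives, after blow-ups, an invariant line subbundle of $M\times\m C_\lambda$. This is an equivariant map $M\to\op{Gr}_1(\m C_\lambda)$. The blow-ups and the map are $G$-equivariant, because $G=HC$ and $H$ acts trivially.

In the same way, starting from the trivial line bundle, we obtain maps $M\to\op{Gr}_1(\m C_\lambda)$ for a finite set of generators $\lambda$ of the character group of $W$. Let $f\colon M\to Z$ be the product of all the maps constructed. The kernel of $W\to Z$ is annihilated by $2$. Each $E_i$ has the same fibre, as a representation of $H$, as the pullback of some algebraic bundle on $Z$. Proposition \ref{generic} now reduces the problem to $(*)$.

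{\it Step 4: the situation $(*)$.}
Suppose first that the kernel of $W\to Z$ contains an involution $t$. Its fixed set $F$ is invariant and has positive codimension. Let $\nu$ be the normal bundle of $F$. Remove from $M\times[-1,1]$ an open tubular neighbourhood of $F\times\{0\}$, and divide by the free involution $(x,s)\mapsto(tx,-s)$. The result is a $G$-bordism between $M$ and $\m P(\nu\oplus\m R)$. Since $f(tx)=f(x)$, the map $f$ extends over it. On $\m P(\nu\oplus\m R)$ the extension factors through $F$ up to equivariant homotopy, so the bundles there are pulled back from $F$. This end of the bordism is algebraic by induction and lemma \ref{operations}(1).

Suppose now that $W\to Z$ is injective. Then $M$ is the pullback of the principal bundle $Z\to Z/W$ under a map from the closed manifold $M/W$ to the torus $Z/W$. The homology of a torus has a basis represented by subtori. So this map is bordant to a sum of maps $Y_j\times T_j\to T_j\subset Z/W$, where the $T_j$ are subtori and the $Y_j$ are closed manifolds. Hence $f$ is equivariantly bordant to the sum of the maps $Y_j\times\tilde T_j\to\tilde T_j\subset Z$, where $\tilde T_j$ is the preimage of $T_j$. A closed subgroup of $Z$ is a nonsingular algebraic set, and $Y_j$ may be taken algebraic by the Nash--Tognoli theorem. These maps are then regular.

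In both cases corollary \ref{bord} completes the proof.
$\Box$

\section{Manifolds without algebraic embeddings}

The main result of this section is that theorem \ref{main} is sharp.

\begin{theorem}
\label{class}
For a compact Lie group $G$ the following are equivalent:
\begin{enumerate}
\item $G$ satisfies {\rm(A)} or {\rm(B)};
\item for every $k$ and every closed subgroup $L\subset G^k$, all equipped $L$-manifolds are algebraic;
\item for every closed subgroup $L\subset G^{18}$, all closed $L$-manifolds have algebraic models.
\end{enumerate}
\end{theorem}

If $G_1$ violates (A) and $G_2$ violates (B), then $G_1\times G_2$ violates both. This gives the statement about classes of groups made in the preface.

\begin{corollary}
\label{connected}
For $n\geqslant24$, each of the groups $U(n)$, $SU(n)$, $Sp(n)$, $SO(2n)$, $SO(2n+1)$ acts on a closed manifold that has no algebraic model.
\end{corollary}

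We begin with the obstruction. Let $W$ be an elementary abelian $2$-group and $W^*=\op{Hom}(W,\m Z_2)$. Let $S$ be a connected compact nonsingular algebraic $W$-set of dimension three on which $W$ acts freely, and put $\Sigma=S/W$. Each $\mu\in W^*$ defines a class $\mu\in H^1(\Sigma)$. Let $\mathcal K=\m R(S)$ be the field of rational functions and $k=\mathcal K^W$. Valuations are assumed to be trivial on $\m R$.

\begin{proposition}
\label{obstruction}
Suppose that
\begin{itemize}
\item[(a)] for each nonzero $t\in W$, the complex points $z$ of $S$ with $\bar z=tz$ are not Zariski dense;
\item[(b)] if a discrete valuation of $k$ ramifies in $\mathcal K$ and its residue field does not contain $\sqrt{-1}$, then its decomposition group has order two.
\end{itemize}
Then $\mu^2\varepsilon=\mu\varepsilon^2$ in $H^3(\Sigma)$ for all $\mu,\varepsilon\in W^*$.
\end{proposition}

{\it Proof.}
Let $S^\circ$ be the open subscheme of $\op{Spec}\m R[S]$ where it is smooth and $W$ acts freely. Choose a smooth projective compactification $Y$ of $S^\circ/W$. The set $\Sigma$ is compact and open in $Y(\m R)$. If its complement in $Y(\m R)$ were nonempty, it would be Zariski dense. But a point of this complement that lies in $S^\circ/W$ lifts to a point $z$ with $\bar z=tz$, $t\ne0$. So $Y(\m R)=\Sigma$ by (a).

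The branch divisor $B\subset Y$ of the extension $\mathcal K/k$ has no real points. After blow-ups over $B$, which do not change $Y(\m R)$, we may assume that $B$ has simple normal crossings. In particular, its $\m R$-irreducible components are smooth.

Choose $f_\eta\in k^*$, $\eta\in W^*$, such that $W$ acts on $\sqrt{f_\eta}\in\mathcal K$ by $(-1)^\eta$. The inertia group of a component $C$ of $B$ is generated by the element $v_C$ with $\eta(v_C)\equiv\op{ord}_Cf_\eta\pmod2$. Write $B=B_1\cup B_2$, where $B_2$ consists of the components whose function fields contain $\sqrt{-1}$, and $B_1$ of the others.

Let $C\subset B_1$ and $\eta(v_C)=0$. Multiplying $f_\eta$ by a square, we make its order along $C$ zero. By (b), $f_\eta|_C$ is then a square. If another component $C'$ of $B$ meets $C$, the order of $f_\eta|_C$ along $C\cap C'$ is congruent to $\eta(v_{C'})$. Hence $\eta(v_{C'})=0$ for all such $\eta$, that is, $v_{C'}=v_C$. This has two consequences.
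\begin{itemize}
\item The exceptional divisor of the blow-up of $C\cap C'$ is unramified. So we may assume that the components of $B_1$ are pairwise disjoint.
\item If $\eta(v_C)=0$, then the double covering defined by $\sqrt{f_\eta}$ is \'etale near $C$, and its restriction to the $\m R$-scheme $C$ is trivial.
\end{itemize}

Let $\sigma$ be complex conjugation. Consider the $6$-manifold $Q=(Y(\m C)\setminus\Sigma)/\sigma$ and the class $\omega\in H^1(Q)$ of its double covering. Denote by $B'$, $B'_1$, $B'_2$ the images in $Q$ of the complex points of $B$, $B_1$, $B_2$. The normalization of $Y$ in $\mathcal K$ gives a principal $W$-covering of $Q\setminus B'$. So every $\eta\in W^*$ defines a class in $H^1(Q\setminus B')$. Put $a=\mu^2\varepsilon+\mu\varepsilon^2$. We claim that $\omega^2a$ vanishes on $O\setminus B'$ for some neighbourhood $O$ of $B'$.

The complex points of a component of $B_2$ form two disjoint pieces exchanged by $\sigma$. So $\omega$ vanishes on the set of points of $B'_2$ that lie on exactly one of its components, and hence on an open neighbourhood $O_1$ of this set. Likewise $\omega$ vanishes on an open neighbourhood $O_2$ of the set of points that lie on exactly two of its components.

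The rest of $B'$ is covered by the components of $B'_1$ and the triple points of $B'_2$. These compact sets are pairwise disjoint. Near a component $C\subset B_1$ the classes $\eta$ with $\eta(v_C)=0$ vanish. So $\mu$ and $\varepsilon$ are multiples of a single class there, and $a=0$. Near a triple point the complement of $B'$ is homotopy equivalent to a $3$-torus. Squares of classes of degree one vanish on a torus, so again $a=0$. Thus $a$ vanishes on $O_3\setminus B'$, where $O_3$ is a disjoint union of neighbourhoods of these compact sets. The product $\omega\cdot\omega\cdot a$ therefore vanishes on $(O_1\cup O_2\cup O_3)\setminus B'$, which proves the claim.

The boundary of a small tubular neighbourhood of $\Sigma$ in $Y(\m C)$ maps onto a hypersurface $\m P(T\Sigma)\subset Q$. This hypersurface is bordant in $Q\setminus B'$ to the boundary of a compact neighbourhood of $B'$ contained in $O$. Hence $\langle\omega^2a,[\m P(T\Sigma)]\rangle=0$. On $\m P(T\Sigma)$ the class $\omega$ is the tautological class. The classes $\mu,\varepsilon$ are pulled back from $\Sigma$, because $\sigma$ acts trivially on the preimage $S$ of $\Sigma$. Integration over the fibres $\m RP^2$ gives $\langle a,[\Sigma]\rangle=0$.
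$\Box$

We shall deduce (a) and (b) from the existence of certain bundles. Let $W=N/H$ for a finite group $N$, and let $E\subset S\times V$ be an algebraic $N$-bundle.

First, $E$ extends over an invariant Zariski open set of complex points. If $\bar z=tz$ at a point of this set and $g\in N$ lifts $t$, then $g\sigma$ is an antilinear operator on the complex fibre $E_z$. Its square is $g^2\in H$.

Second, let $\mathcal O\subset\mathcal K$ be a discrete valuation ring with residue field $\kappa'$, and let $\kappa$ be the residue field of $\mathcal O\cap k$. The rational sections of $E$ that lie in $\mathcal O\otimes V$ form a lattice. Its reduction $\bar E$ is a $\kappa'$-space of dimension $\op{rk}E$. Lifts to $N$ of elements of the decomposition group act on $\bar E$ semilinearly, and lifts of elements of the inertia group act linearly. The group $H$ acts on $\bar E$ with the same character as on the fibres of $E$. The decomposition group acts on $\kappa'$ with fixed field $\kappa$.

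\begin{example}
\label{ex2}
We construct a $9$-manifold without an algebraic model, acted on by a subgroup $N\subset D_8^6$.

Let $W=\m Z_2^4$, with basis $e_i$ and coordinates $x_i$. Consider the map
$$
q=\bigl(x_1x_2,\ x_1x_3,\ x_2x_3,\ (x_1+x_2)^2,\ (x_2+x_3)^2,\ x_4^2\bigr)\colon W\to\m Z_2^6 .
$$
It is injective. Indeed, the last three components determine a vector up to $e_1+e_2+e_3$, and the first three all vanish on exactly one of the two candidates.

The group $D_8$ is a central extension of $\m Z_2^2$ by $\m Z_2$ in which an element over $(x,y)$ has square $xy$. Each component of $q$ is written as a product of two linear forms, and these twelve forms embed $W$ in $(\m Z_2^2)^6$. Let $N\subset D_8^6$ be the preimage of $W$. It is a central extension of $W$ by $H=\m Z_2^6$ with squaring map $q$. If $ngn^{-1}=g^{-1}$, then $(gn)^2=n^2$, and $g\in H$ by the injectivity of $q$. Thus
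\begin{equation}
\label{nonreal}
\text{no element of $N\setminus H$ is conjugate to its inverse.}
\end{equation}

Let $\Sigma=(\m RP^2\#\m RP^2\#\m RP^2)\times S^1$. Its fundamental group is $\langle a_1,a_2,a_3\mid a_1^2a_2^2a_3^2\rangle\times\langle a_4\rangle$. Send $a_i$ to a lift of $e_i$. This defines a homomorphism to $N$, because $q(e_1)+q(e_2)+q(e_3)=0$ and the lifts of $e_4$ are central. In $H^3(\Sigma)$ we have $x_1^2x_4\ne0$ and $x_1x_4^2=0$.

Let $\tilde\Sigma$ be the associated principal $N$-covering. The manifold $S=\tilde\Sigma/H$ is connected. The six coordinate characters $\chi_j\colon H\to\{\pm1\}$ define $N$-equivariant line bundles $L_j=\tilde\Sigma\times_H\m R_{\chi_j}$ on $S$. Put
$$
M=\m P(L_1\oplus\ldots\oplus L_6\oplus\m R).
$$
The set $M^H$ consists of $S=\m P(\m R)$ and the submanifolds $\m P(L_j)$. The tangent representation along $\m P(L_j)$ contains the characters $\chi_j\chi_l$, $l\ne j$, which do not occur along $S$.

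Suppose that $M$ has an algebraic model. By lemma \ref{operations}(4), $(S;L_j)$ is algebraic. We check (a) and (b).

(a) The square of an antilinear automorphism of a complex line is positive. So $\chi_j(g^2)=1$ for all $j$, and $g^2=1$. For $t\ne0$ this contradicts (\ref{nonreal}).

(b) Let $g$ lift a nonzero element of an inertia group. It acts on $\bar L_j$ by a scalar $\beta_j$ with $\beta_j^2=\chi_j(g^2)$. Since $g^2\ne1$, we have $\sqrt{-1}\in\kappa'$. If $\sqrt{-1}\notin\kappa$, then some lift $n$ of an element of the decomposition group changes the sign of $\sqrt{-1}$. Then $ngn^{-1}$ acts on $\bar L_j$ by $\beta_j^{-1}$. The element $ngn^{-1}g\in H$ acts trivially on all the $\bar L_j$, so it is trivial. This contradicts (\ref{nonreal}). Hence there are no valuations of the kind considered in (b).

Proposition \ref{obstruction} gives $x_1^2x_4=x_1x_4^2$, a contradiction.
\end{example}

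\begin{example}
\label{exp}
For an odd prime $p$ we construct a $45$-manifold without an algebraic model, acted on by a subgroup $N_p\subset D_{2p}^7\times\m Z_4^3$. All Sylow subgroups of $N_p$ are abelian.

Let $A=\m Z_4^3$ and $W=A/2A$, with basis $e_i$, $i\in\m Z_3$. Put $N_p=\m Z_p^7\rtimes A$. The generators $c_\varepsilon$ of $\m Z_p^7$ are indexed by the nonzero $\varepsilon\in W^*$. An element $g\in A$ inverts $c_\varepsilon$ if $\varepsilon(g)=1$ and fixes it otherwise. Let $H=\m Z_p^7\times2A$, so that $N_p/H=W$.

Let $\Sigma$ be the connected sum of three copies of $\m RP^2\times S^1$. In the $i$-th copy, send the generator of $\pi_1(\m RP^2)$ to $e_i$ and the generator of $\pi_1(S^1)$ to $e_{i+1}$. This defines a connected principal $W$-covering $S\to\Sigma$. The bilinear form
$$
r(\mu,\varepsilon)=\langle\mu^2\varepsilon,[\Sigma]\rangle=\sum_{i\in\m Z_3}\mu(e_i)\varepsilon(e_{i+1})
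$$
on $W^*$ is nondegenerate and not symmetric.

Call a pair of nonzero elements $(\mu,\varepsilon)$ {\it admissible} if $r(\mu,\varepsilon)=0$. There are $21$ such pairs. For each of them we construct a plane bundle on $S$.

Let $N_p$ act on $\m C$ as follows: $c_\varepsilon$ multiplies by $e^{2\pi i/p}$, the other generators of $\m Z_p^7$ act trivially, and $g\in A$ acts by conjugation if $\varepsilon(g)=1$ and trivially otherwise. Let $N_p$ act on $\m R^2$ through $A$ by rotations, in such a way that $g^2$ acts as $(-1)^{\mu(g)}$. The group $H$ acts on $\m C\otimes_{\m R}\m R^2$ by complex scalars, and $W$ permutes the complex lines in this space. These lines form a sphere in the space of traceless Hermitian matrices. An element $g$ acts on the two-dimensional real symmetric part of that space by $(-1)^{\mu(g)}$, and on the imaginary part by $(-1)^{\varepsilon(g)}$.

The associated bundle of rank three over $\Sigma$ has $w_3=\mu^2\varepsilon=0$. Its twisted integral Euler class is annihilated by $2$. It lies either in $\m Z$, or in a group $\m Z_2$ on which reduction modulo $2$ is injective. So the Euler class vanishes, and the sphere bundle has a section. Equivalently, there is an $N_p$-invariant family $E_{\mu,\varepsilon}$ of complex lines over $S$. We regard it as a real plane bundle. The operator $J=(c_\varepsilon-c_\varepsilon^{-1})/(2\sin(2\pi/p))$ on it has trace zero and satisfies
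\begin{equation}
\label{rel}
J^2=-1,\qquad gJ=(-1)^{\varepsilon(g)}Jg,\qquad g^2=(-1)^{\mu(g)}\qquad(g\in A).
\end{equation}

Put $M=\m P\bigl(\bigoplus E_{\mu,\varepsilon}\oplus\m R\bigr)$. Then $M^H=S$, and the $E_{\mu,\varepsilon}$ are the $H$-isotypic components of the normal bundle of $S$. Suppose that $M$ has an algebraic model. By lemma \ref{operations}(4), $(S;E_{\mu,\varepsilon})$ is algebraic.

For a nonzero $v\in W$ there is exactly one $\varepsilon$ such that $r(\cdot,\varepsilon)$ is evaluation at $v$. Every other nonzero $\varepsilon$ belongs to an admissible pair with $\mu(v)=1$. We use this to check (a) and (b).

(a) Given $t\ne0$, choose an admissible pair with $\mu(t)=\varepsilon(t)=1$ and a lift $g\in A$ of $t$. The operator $g\sigma$ on the complex fibre of $E_{\mu,\varepsilon}$ is antilinear and anticommutes with $J$. So it preserves the line on which $J=i$. By (\ref{rel}) its square is $-1$, which is impossible on a line.

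(b) Let $v\ne0$ generate the inertia group, let $g\in A$ lift $v$, and suppose that $\sqrt{-1}\notin\kappa$. Take an admissible pair with $\mu(v)=1$ and $\varepsilon(v)=0$. On the plane $\bar E_{\mu,\varepsilon}$ the linear operator $g$ commutes with the nonscalar operator $J$. So $g=\alpha+\beta J$ with $\alpha,\beta\in\kappa'$. Since $g^2=-1$, either $g=\alpha$ with $\alpha^2=-1$, or $g=\pm J$.

Every element of the decomposition group has a lift in $A$, and this lift commutes with $g$. In the first case it follows that $\alpha\in\kappa$, which is excluded. In the second case the lifts commute with $J$, so $\varepsilon$ vanishes on the decomposition group by (\ref{rel}). This applies to at least two of the three nonzero $\varepsilon$ with $\varepsilon(v)=0$. Hence the decomposition group is $\{0,v\}$.

By proposition \ref{obstruction} the form $r$ is symmetric, a contradiction.
\end{example}

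{\it Proof of theorem \ref{class}.}
Theorem \ref{main} shows that (1) implies (2), and (2) clearly implies (3). Suppose that (3) holds. If a group acts on $M$ through a quotient, then an algebraic model of $M$ lies in the fixed subspace of the kernel, so it is also a model for the quotient. Hence neither $N$ nor any $N_p$ is a section of $G^{18}$. In particular, $D_8$ is not a section of $G^3$.

We first show that every finite $2$-subgroup of $G$ is abelian. A nonabelian one has a section $R=\langle a,b\rangle$ in which $z=[a,b]$ is central of order two. Take $g=(a,1,a)$ and $h=(1,b,b)$ in $R^3$. The elements $g^2,h^2$ are central, and the subgroup they generate does not contain $[g,h]=(1,1,z)$. So $\langle g,h\rangle/\langle g^2,h^2\rangle\cong D_8$, a contradiction.

It follows that $G$ contains neither $SU(2)$ nor $SO(3)$, so its identity component is a torus $T$. Let $P$ be the preimage of a Sylow $2$-subgroup of $G/T$. The class of the extension $P$ in $H^2(P/T;T)$ is annihilated by a power $2^e$, so it comes from the $2^e$-torsion subgroup of $T$. Hence some finite $2$-subgroup meets all components of $P$. Its products with the $2^j$-torsion subgroups of $T$ form an increasing sequence of finite $2$-groups with dense union. So $P$ is abelian.

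Suppose that $G$ satisfies neither (A) nor (B). Then $G$ contains $\m Z_4$, and $P/T$ is not normal in $G/T$. The quotient of $G/T$ by its largest normal $2$-subgroup therefore contains an involution. By Baer's theorem \cite[Theorem 2.13]{I}, an involution that lies in no normal $2$-subgroup of a finite group inverts an element of odd prime order $p$. So $D_{2p}$ is a section of $G$, and $N_p$ is a section of $G^{10}$. This is a contradiction.
$\Box$

{\it Proof of corollary \ref{connected}.}
Let $G$ be one of the listed groups, $T$ a maximal torus and $\mathcal W$ the Weyl group, viewed as a group of automorphisms of $T$. Take $N$ and $M$ from example \ref{ex2}. We have $N\subset D_8^6\subset S_{24}\subset\mathcal W$. Put $N'=N\times\{\pm1\}$ if $-1\in\mathcal W\setminus N$, and $N'=N$ otherwise. Let $L$ be the preimage of $N'$ in the normalizer of $T$. It acts on $M$ through $N$.

Choose a character $\lambda$ of $T$ with trivial stabilizer in the group $\pm\mathcal W$. Let $U$ be the real representation underlying $\op{Ind}_T^L\lambda$, and consider the $G$-manifold
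$$
G\times_L\bigl(M\times\m P(U\oplus\m R)\bigr).
$$
Its $T$-fixed set is the disjoint union of the translates $wM$, $w\in\mathcal W/N'$. The normal representation of $wM$ is $(\mathfrak g/\mathfrak t)\oplus wU$. The weights of $U$ form the set $\pm N'\lambda$, so $wU\cong U$ over $T$ only for $w\in N'$. By lemma \ref{operations}(4), an algebraic model of this $G$-manifold would contain an algebraic model of the $N$-manifold $M$. There is no such model.
$\Box$

\end{document}
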